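# The Fatou theorem on all non-flat noncompact harmonic manifolds: purely exponential volume growth is automatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dewan proved a Fatou theorem for Laplace eigenfunctions on a harmonic manifold under three hypotheses: non-positive curvature, purely exponential volume growth, and a doubling condition at infinity. We remove all three. The main step is to prove that every non-flat, noncompact, simply connected harmonic manifold has purely exponential volume growth. This answers a question of Knieper and Peyerimhoff. Together with known rigidity theorems, it also gives the Lichnerowicz conjecture for all compact harmonic manifolds. Our Fatou theorem includes complex eigenvalues and the edge of the spectrum, and it applies to every positive eigenfunction.

## 1. Introduction

Throughout, $X$ is a complete, simply connected, noncompact harmonic manifold of dimension $n\ge2$. In polar coordinates about any point its volume form is $A(r)\,dr\,dv$, with one fixed function $A$. Put
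$$h=\lim_{r\to\infty}A'(r)/A(r),\qquad \rho=h/2 .$$
By Ranjan–Shah [RS] and Nikolayevsky [Ni], $h>0$ unless $X$ is flat. One says that $X$ has *purely exponential volume growth* if $A(r)\asymp e^{hr}$ for $r\ge1$.

### Previous results

Dewan [De, Theorem 1.4] proved that normalized Poisson integrals of measures, with eigenvalue $\beta^2-\rho^2$ and $\beta>0$, have non-tangential limits almost everywhere. He assumes that $X$ is non-positively curved, has purely exponential volume growth, and has a doubling visibility measure. Under the first two hypotheses he obtains sharp bounds for radial exceptional sets [De, Theorems 1.5, 1.6]. Under all three he treats superharmonic functions [De, Theorem 1.10]. He asks whether doubling is automatic and whether a Martin representation holds for these eigenvalues [De, §9].

Earlier Fatou theorems concern symmetric spaces [Mi, Sj], pinched negative curvature [AS], and weakly coercive operators on Gromov hyperbolic manifolds [An]. Zimmer [Zi] identified the Martin boundary for harmonic functions on every non-flat $X$.

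Knieper [Kn] showed that purely exponential growth is equivalent to Gromov hyperbolicity, to rank one, and to the Anosov property of the geodesic flow. He proved these properties for non-flat $X$ without focal points, which includes the non-positively curved case. Whether they hold for every non-flat $X$ is Question (A) of Knieper and Peyerimhoff [KP1]. To my knowledge it has remained open, even when $X$ has a compact quotient.

### New results

**Theorem A.** *If $X$ is not flat, there are $c,\varepsilon>0$ such that*
$$A(r)=c\,e^{hr}\bigl(1+O(e^{-\varepsilon r})\bigr)\qquad(r\to\infty).$$
*Consequently $X$ is Gromov hyperbolic, has rank one, and has Anosov geodesic flow.*

**Corollary.** *Every compact harmonic manifold is flat or locally symmetric of rank one.*

*Proof.* If the universal cover is compact, this is Szabó's theorem [Sz]. Otherwise the cover is flat or, by Theorem A, of rank one. A rank one $X$ with a compact quotient is a negatively curved symmetric space. This is proved in [Kn, §3], using the theorems of Foulon–Labourie, Benoist–Foulon–Labourie and Besson–Courtois–Gallot. ∎

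By Theorem A, a non-flat $X$ has a Gromov boundary $\partial X$. Fix $o\in X$. Geodesic rays identify $\partial X$ with the unit sphere $S_oX$ (see [KP2] and [BKP, §2]). We use the following notation.

- $\lambda_o$ is the normalized spherical measure on $\partial X$, called the visibility measure.
- $\gamma_\xi$ is the ray from $o$ to $\xi$, and $B_\xi$ is its Busemann function.
- $|x|=d(o,x)$, and $\xi_x$ is the endpoint of the ray from $o$ through $x$.
- $\nu(\xi,\eta)=e^{-(\xi|\eta)_o}$ is the visual quasi-metric, with balls $\mathscr B(\xi,t)$ and Hausdorff measures $\mathcal H^s$.

For $a>0$ define the non-tangential and weakly tangential regions
$$\Gamma_a(\xi)=\{x:\nu(\xi_x,\xi)<ae^{-|x|}\},\qquad 
\Gamma^*_a(\xi)=\{x:\nu(\xi_x,\xi)<a(1+|x|)^{1/h}e^{-|x|}\}.$$
By (5.1) below, the regions $\Gamma_a$ give the same non-tangential limits as the cones of [De]. For $\beta\in\mathbb C$ and a complex measure $\mu$ on $\partial X$, put
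$$\mathcal P_\beta\mu(x)=\int_{\partial X}e^{-(\rho+\beta)B_\eta(x)}\,d\mu(\eta).$$
This function solves $\Delta u=(\beta^2-\rho^2)u$. Moreover $\mathcal P_\beta\lambda_o(x)=\varphi_\beta(|x|)$ is the radial solution with value $1$ at $o$ [BKP, §5].

**Theorem B.** *Let $X$ be any non-flat, noncompact, simply connected harmonic manifold.*

1. *We have $\lambda_o(\mathscr B(\xi,t))\asymp t^h$ for $\xi\in\partial X$ and $0<t\le1$. In particular $\lambda_o$ is doubling.*

2. *There are constants $c_\beta\neq0$ such that $\varphi_\beta(r)\sim c_\beta e^{(\beta-\rho)r}$ for $\operatorname{Re}\beta>0$, and $\varphi_0(r)\sim c_0re^{-\rho r}$. For every complex measure $\mu$, the following holds at $\lambda_o$-almost every $\xi$, for all $\operatorname{Re}\beta>0$ and all $a$:*
$$\frac{\mathcal P_\beta\mu(x)}{\varphi_\beta(|x|)}\longrightarrow\frac{d\mu_{ac}}{d\lambda_o}(\xi)\qquad\text{as }x\to\xi\text{ in }\Gamma_a(\xi).$$
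*For $\beta=0$ the same holds in the larger regions $\Gamma_a^*(\xi)$.*

3. *Every positive eigenfunction of $\Delta$ equals $\mathcal P_\beta\mu$ for a unique $\beta\ge0$ and a unique finite positive measure $\mu$.*

4. *Let $\sigma=\operatorname{Re}\beta\ge0$, $0\le\alpha\le h$ and $\alpha+\sigma>0$. For a complex measure $\mu$ put*
$$L_a(\xi)=\limsup_{\Gamma_a(\xi)\ni x\to\xi}e^{-(\alpha+\sigma-\rho)|x|}\,|\mathcal P_\beta\mu(x)|.$$
*Then $\bigcup_a\{L_a>0\}$ is a countable union of sets of finite $\mathcal H^{h-\alpha}$-measure, and $\bigcup_a\{L_a=\infty\}$ is $\mathcal H^{h-\alpha}$-null. Conversely, if $\beta$ is real and $\mathcal H^{h-\alpha}(E)=0$, there is $\mu\geq 0$ for which even the radial upper limit is infinite on $E$.*

5. *Let $f>0$ be superharmonic with Riesz measure $\psi\,d\mathrm{vol}$, where $\int e^{-h|y|}\psi^p\,d\mathrm{vol}<\infty$ for some $p>n/2$. Then $f$ and its greatest harmonic minorant have the same finite non-tangential limit almost everywhere.*

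Part 2 contains [De, Theorem 1.4], with the constant there equal to $C_\beta=1/c_\beta$. Parts 1 and 3 answer the two questions from [De] mentioned above. The main novelty is Theorem A. Once it is known, Theorem B follows by adapting established methods, which are credited in §5.

**Outline of the proof of Theorem A.** If the theorem fails, then $A(r)\sim cr^ke^{hr}$ with $k\ge1$. We first show that Busemann functions depend smoothly on their direction, on some open set of directions. The rescaled dual metrics of large spheres then have a nonzero limit $Q$. Along the directions of $Q$, small visual angles are small from every point of $X$ simultaneously. This contradicts a Hardy inequality whose potential contains the long-range term $\rho k/r$.

## 2. Preliminaries

We use the following standard facts; see [Kn, §2] and [BKP, §2]. The manifold $X$ is real analytic and has no conjugate points, and each $\exp_x$ is a diffeomorphism. With $d_x=d(x,\cdot)$ and $m=A'/A$, we have $\Delta d_x=m(d_x)$, and $m$ decreases to $h$. Put
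$$\kappa=-m'\ge0,\qquad V=\tfrac14m^2+\tfrac12m'.$$
From now on $h>0$.

For a unit vector $v$, the functions $d(\cdot,\gamma_v(r))-r$ decrease to the Busemann function $b_v$. Their Laplacians tend to $h$ locally uniformly. By interior elliptic estimates, the convergence is in $C^1_{\rm loc}$, the limit $b_v$ is smooth, and
$$|\nabla b_v|=1,\qquad\Delta b_v=h.$$

Let $W_x(z)=-\nabla d_z(x)\in S_xX$ be the direction from $x$ to $z$. We regard $W_x$ as a map into the fixed Euclidean space $T_xX$. Differentiating $\Delta_zd(x,z)=m(d(x,z))$ in $x$, and then using $|W_x|=1$, gives
$$\Delta W_x=-\kappa(d_x)W_x,\qquad|\nabla W_x|^2=\kappa(d_x).\tag{2.1}$$

Write $O^*(r^{-2})$ for a function which, together with each of its derivatives, is $O(r^{-2})$.

**Lemma 1.** *One of the following holds.*

(a) *There are $c,\varepsilon>0$ such that $e^{-hr}A(r)-c$ and each of its derivatives is $O(e^{-\varepsilon r})$.*

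(b) *There is an integer $k\ge1$ such that*
$$m=h+\frac kr+O^*(r^{-2}),\qquad\kappa=O^*(r^{-2}),\qquad V=\rho^2+\frac{\rho k}r+O^*(r^{-2}).\tag{2.2}$$

*Proof.* By [Ni, Theorem 2], $A$ is an exponential polynomial. So $a(r)=e^{-hr}A(r)$ is a finite sum of nonzero polynomials times distinct complex exponentials. Let $\sigma$ be the largest real part of an exponent, and let $k$ be the largest degree occurring with that real part. Then
$$a=e^{\sigma r}r^k\bigl(p+O(1/r)\bigr),\qquad a'=e^{\sigma r}r^k\bigl(\sigma p+p'+O(1/r)\bigr),$$
where $p\not\equiv0$ is a real trigonometric polynomial with arbitrary real frequencies.

Such polynomials are almost periodic, so their supremum on $\mathbb R$ equals their upper limit at $+\infty$. Since $a'/a\to0$, it follows that $\sigma p+p'\equiv0$. As $p$ is bounded on $\mathbb R$, we get $\sigma=0$ and $p\equiv c>0$. If $k=0$, this is (a).

If $k\ge1$, then $\log a=\log c+k\log r+p_1(r)/r+O^*(r^{-2})$ for another trigonometric polynomial $p_1$. Hence
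$$0\ge m'=p_1''/r+O(r^{-2}).$$
Almost periodicity gives $p_1''\le0$ on $\mathbb R$, so the bounded function $p_1$ is constant. This gives (2.2). ∎

To prove Theorem A we must exclude (b).

## 3. Smooth dependence of Busemann functions on the direction

Let $w\in SX$ and let $S$ be a symmetric endomorphism of $w^\perp$. Denote by $J_{w,S}$ the normal Jacobi tensor along $\gamma_w$ with $J(0)=I$ and $J'(0)=-S$.

**Lemma 2.** *For each $w\in SX$ there is exactly one symmetric $S=U(w)$ such that*
$$\det J_{w,S}(t)=e^{-ht}\qquad\text{for all }t\ge0.\tag{3.1}$$
*Extend it by $U(w)w=0$. Then every Busemann function $b$ satisfies $\nabla^2b=U(-\nabla b)$ on $X$. Moreover, $U$ is smooth on a nonempty open set $\mathcal O\subset SX$.*

*Proof.* *Existence.* The flow of $-\nabla b$ is $y\mapsto\exp_y(-t\nabla b(y))$. Its Jacobian is $e^{-ht}$, because $\Delta b=h$. So (3.1) holds for $w=-\nabla b(x)$ and $S=\nabla^2b(x)|_{w^\perp}$. Every $w$ arises in this way, with $b=b_w$.

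*Uniqueness.* Suppose that $J=J_{w,S}$ satisfies (3.1). Then $J$ is invertible on $[0,\infty)$, and it is Lagrangian since $S$ is symmetric. Put $H_R=\int_0^R(J^*J)^{-1}ds$. By reduction of order,
$$Z_R(t)=J(t)\int_t^R(J^*J)^{-1}(s)\,ds\;H_R^{-1}$$
is the Jacobi tensor with $Z_R(0)=I$ and $Z_R(R)=0$. This tensor does not depend on $S$, and $\det Z_R(t)=A(R-t)/A(R)$. Therefore
$$-Z_R'(0)-S=H_R^{-1}$$
is positive definite with trace $m(R)-h$, which tends to $0$. Thus $S=-\lim Z_R'(0)$.

*Smoothness.* The pairs $(w,S)$ form a real analytic vector bundle over $SX$. The function $\det J_{w,S}(t)$ is real analytic in $(w,S,t)$. Hence the graph of $U$ is the zero set of the real analytic function
$$(w,S)\longmapsto\int_0^1\bigl(\det J_{w,S}(t)-e^{-ht}\bigr)^2dt.$$
By Łojasiewicz's stratification theorem [BM, §2], such a zero set is a countable union of analytic submanifolds.

The graph projects onto $SX$. By Sard's theorem, the projection restricted to one of these submanifolds is a submersion at some point. It is also injective, so it is a local diffeomorphism there. Its local inverse is $w\mapsto(w,U(w))$. ∎

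**Proposition 3.** *There are a point $o\in X$ and a nonempty open set $\Omega\subset S_oX$ such that $(v,x)\mapsto b_v(x)$ is $C^\infty$ on $\Omega\times X$.*

*Proof.* Choose $v_*\in\mathcal O$ and let $o$ be its footpoint. Let $v\in S_oX$, $y\in T_oX$ and $c(t)=\exp_o(ty)$. By Lemma 2, the field $w(t)=-\nabla b_v(c(t))$ solves
$$\frac{Dw}{dt}=-U(w)\dot c,\qquad w(0)=v.$$
This equation is smooth while $w\in\mathcal O$. Also $b_v(c(1))=-\int_0^1\langle w,\dot c\rangle\,dt$. By uniqueness and smooth dependence for ODEs, $b_v(x)$ is smooth for $v$ in a neighbourhood $\Omega'$ of $v_*$ and $x$ in a ball $B(o,2r_0)$.

We extend this to all $x$ by an argument in the spirit of Bernstein's theorem on separate analyticity. Shrink $\Omega'$ and identify it with an open subset of the torus $\mathbb T^{n-1}$. Take $\chi\in C_c^\infty(\Omega';[0,1])$ equal to $1$ on a nonempty open set $\Omega$, and put
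$$f(v,x)=\chi(v)\bigl(b_v(x)-b_{v_*}(x)\bigr).$$
This function is Borel, harmonic in $x$, and bounded by $2d(o,x)$. Its Fourier coefficients $f_\ell(x)$, $\ell\in\mathbb Z^{n-1}$, are therefore harmonic on $X$ and obey the same bound. On $B(o,r_0)$ they are uniformly $O(|\ell|^{-N})$ for every $N$.

We now use propagation of smallness [ARRV, Theorem 5.1], in global normal coordinates. For each $R>r_0$ there are $C$ and $\theta\in(0,1)$ such that every harmonic function $u$ satisfies
$$\|u\|_{L^2(B(o,R))}\le C\,\|u\|_{L^2(B(o,r_0))}^{\theta}\,\|u\|_{L^2(B(o,R+1))}^{1-\theta}.$$
Together with interior estimates, this shows that every derivative of $f_\ell$ is $O(|\ell|^{-N})$ on every compact set, for every $N$.

So $\sum_\ell f_\ell(x)e^{i\ell\cdot v}$ is smooth on $\mathbb T^{n-1}\times X$. For each $v$ it is harmonic in $x$ and equals $f(v,x)$ on $B(o,r_0)$. By unique continuation it equals $f(v,x)$ on all of $X$. ∎

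## 4. Proof of Theorem A

Assume that case (b) of Lemma 1 holds. Take $o$ and $\Omega$ from Proposition 3. For $x\in X$ define the smooth map
$$w_x:\Omega\to S_xX,\qquad w_x(v)=-\nabla b_v(x).$$
Let $g_x=\langle dw_x,dw_x\rangle$ be the pulled-back quadratic form. It is positive semidefinite and smooth in $(v,x)$, and $g_o$ is the round metric. For a contravariant symmetric tensor $P$, write $P:g=P^{ij}g_{ij}$.

We use polar coordinates $z=\gamma_v(r)$ about $o$. A function $\phi(v)$ is also regarded as the function $\phi\circ W_o$ on $X\setminus\{o\}$. Then
$$|\nabla\phi|^2=G_r(d\phi,d\phi),$$
where $G_r$ is the dual metric of the geodesic sphere of radius $r$. By (2.1), $G_r:g_o=\kappa(r)=O(r^{-2})$.

Fix a real $\zeta\in C_c^\infty((1,2))$ with $k\int\zeta(s)^2s^{-2}ds=1$. Put
$$d\tau_R=R\,\zeta(r/R)^2\,dr\,dv,\qquad Q_R(v)=R\int\zeta(r/R)^2\,G_r(v)\,dr.$$
The tensors $Q_R$ are positive semidefinite and uniformly bounded for $R\geq1$. Along some sequence $R\to\infty$ they converge weak-$*$ in $L^\infty(S_oX)$ to a bounded positive semidefinite tensor $Q$. All limits in $R$ below are taken along this sequence.

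### Step 1. Two radial limits

**Lemma 4.** *Fix $x\in X$, and evaluate $d_x$ at $\gamma_v(r)$. Then, pointwise and boundedly in $v$,*
$$R\int\kappa(d_x)\,\zeta(r/R)^2\,dr\to1,\tag{4.1}$$
$$R\int\bigl(V(d_x)-V(r)\bigr)\zeta(r/R)^2\,dr\to-\rho\,b_v(x).\tag{4.2}$$

*Proof.* Let $F=\alpha_0+\alpha_1/r+F_1$ with $F_1=O^*(r^{-2})$, and write $b=b_v(x)$. Consider
$$R\int\bigl(F(d_x)-F(r)\bigr)\zeta(r/R)^2\,dr.$$
It is bounded uniformly in $v$, since $F'=O(r^{-2})$ and $|d_x-r|\le d(o,x)$. Since $d_x-r\to b$, replacing $d_x$ by $r+b$ changes it by $o(1)$.

After this replacement, $F_1$ contributes
$$R\int F_1(r)\bigl[\zeta((r-b)/R)^2-\zeta(r/R)^2\bigr]dr=O(1/R).$$
The contribution of $\alpha_1/r$ tends to $-\alpha_1b\int\zeta^2s^{-2}ds=-\alpha_1b/k$. Taking $F=V$ gives (4.2).

Taking $F=\kappa$, for which $\alpha_1=0$, shows that we may replace $d_x$ by $r$ in (4.1). Integration by parts then gives
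$$R\int\kappa(r)\zeta(r/R)^2dr=\int(m(r)-h)\,(\zeta^2)'(r/R)\,dr\to k\int\frac{(\zeta^2)'(s)}s\,ds=1.\qquad∎$$

### Step 2. The trace of $Q$ is the same from every point

**Lemma 5.** *For almost every $v\in\Omega$, we have $Q(v):g_x(v)=1$ for all $x\in X$.*

*Proof.* Fix $x$ and a real $\phi\in C_c^\infty(\Omega)$. On the cone over $\Omega$, for large $r$, consider the $T_xX$-valued function
$$D=W_x-w_x\circ W_o.$$
We have $|D|\le2$. For each $v$ we have $D(\gamma_v(r))\to0$, because $d(\cdot,\gamma_v(r))-r\to b_v$ in $C^1_{\rm loc}$.

We claim that for $v\in\operatorname{supp}\phi$ and $R\le r\le2R$, with $R$ large,
$$|\nabla D|+|\nabla\phi|\le C/R,\qquad|\Delta D|\le C/R^2,\qquad|\partial_rD|\le C/R^2.\tag{4.3}$$
Here $C$ may depend on $x$ and $\phi$.

The first two bounds follow from (2.1), (2.2) and the chain rule, after extending $w_x$ and $\phi$ homogeneously of degree zero in $T_oX$. For the third, note that $dW_o(\nabla d_o)=0$ and $dW_x(\nabla d_x)=0$. Hence
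$$\partial_rD=dW_x(\nabla d_o-\nabla d_x).$$
At the point $z$ we have $\nabla d_o-\nabla d_x=W_z(x)-W_z(o)$. Applying (2.1) to $W_z$ along the segment from $o$ to $x$ bounds this difference by $C/R$. Since also $|dW_x|\le C/R$, the claim follows.

Write $d\tau_R=\omega(r)\,d\mathrm{vol}$, where $\omega=R\zeta(r/R)^2/A(r)$. Then $|A\omega'|\le CR$. Integration by parts and (4.3) give
$$\begin{aligned}
\int\phi^2|\nabla D|^2d\tau_R
&=-\int\bigl\langle D,\ \phi^2\Delta D+2\phi\,dD(\nabla\phi)\bigr\rangle\,d\tau_R-\iint\phi^2\langle D,\partial_rD\rangle\,A\omega'\,dr\,dv\\
&\le\frac CR\int_R^{2R}\!\!\int_{\operatorname{supp}\phi}|D|\,dv\,dr .
\end{aligned}$$
The right side tends to $0$ by dominated convergence.

By (2.1) and (4.1), $\int\phi^2|\nabla W_x|^2d\tau_R\to\int\phi^2dv$. The triangle inequality in $L^2(\phi^2d\tau_R)$ now gives
$$\int\phi^2\,(Q:g_x)\,dv=\lim\int\phi^2\,|\nabla(w_x\circ W_o)|^2d\tau_R=\int\phi^2dv.$$
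So $Q:g_x=1$ almost everywhere on $\Omega$. Apply this to a countable dense set of points $x$, and use the continuity of $g_x(v)$ in $x$. ∎

### Step 3. A Hardy inequality at infinity

**Lemma 6.** *Let $C_\zeta=\int(\zeta')^2$. For all $x\in X$ and all real $\phi\in C_c^\infty(\Omega)$,*
$$-\rho\int b_v(x)\,\phi^2\,dv\le\int\bigl(C_\zeta\,\phi^2+Q(d\phi,d\phi)\bigr)\,dv.\tag{4.4}$$

*Proof.* The function $\Psi_x=A(d_x)^{-1/2}$ satisfies $\Delta\Psi_x=-V(d_x)\Psi_x$ away from $x$. Hence the positive function $u=\Psi_x/\Psi_o$ satisfies
$$-\operatorname{div}(\Psi_o^2\nabla u)=\bigl(V(d_x)-V(r)\bigr)\Psi_o^2\,u.$$
Multiply by $f^2/u$, where $f\in C_c^\infty(X\setminus\{o,x\})$, and integrate by parts. We have $\langle\nabla u,\nabla(f^2/u)\rangle\le|\nabla f|^2$ and $\Psi_o^2\,d\mathrm{vol}=dr\,dv$. Therefore
$$\iint\bigl(V(d_x)-V(r)\bigr)f^2\,dr\,dv\le\iint|\nabla f|^2\,dr\,dv.$$
Take $f=\sqrt R\,\zeta(r/R)\phi(v)$. The right side equals $\int(C_\zeta\phi^2+Q_R(d\phi,d\phi))\,dv$. Let $R\to\infty$ and use (4.2). ∎

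The right side of (4.4) does not depend on $x$. We will localize the inequality to a submanifold on which the left side is unbounded.

### Step 4. A foliation tangent to $Q$

For $v\in\Omega$ let
$$\mathcal C(v)=\{P\ge0:\ P:g_x(v)=P:g_o(v)\text{ for all }x\in X\}.$$
By Lemma 5, $Q(v)$ is a nonzero element of $\mathcal C(v)$ for almost every $v$.

**Lemma 7.** *There are $v_0\in\Omega$, an integer $1\le p\le n-1$, and coordinates $(y,s)\in\mathbb R^p\times\mathbb R^{n-1-p}$ centred at $v_0$, with the following properties.*

(i) *For $v$ in this chart, every $P\in\mathcal C(v)$ has range in the span of the $\partial/\partial y_i$.*

(ii) *There is a neighbourhood $Y$ of $0\in\mathbb R^p$ such that $|w_x(y,0)-w_x(v_0)|\le1$ for all $y\in Y$ and all $x\in X$.*

*Proof.* We work in a coordinate patch, so that tensors are matrices. We shall replace $\Omega$ several times by a nonempty open subset.

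Choose a point where the dimension $l$ of $\operatorname{span}\{g_x(v)-g_o(v):x\in X\}$ is maximal. Near this point the span has a basis $a_i(v)=g_{x_i}(v)-g_o(v)$, $1\le i\le l$, with fixed points $x_i$. For any $l$-tuple $a$ of symmetric matrices put
$$\mathcal C_a=\{P\ge0:\ P:a_i=0\text{ for }1\le i\le l\}.$$
Then $\mathcal C(v)=\mathcal C_{a(v)}$, and $v\mapsto a(v)$ is smooth.

Let $P_0\in\mathcal C_a$ have maximal rank. For $P\in\mathcal C_a$, the matrix $P_0+P$ lies in $\mathcal C_a$ and has range $\operatorname{ran}P_0+\operatorname{ran}P$. So $\operatorname{ran}P\subset\operatorname{ran}P_0$. Taking $M=P_0^{1/2}$, we see that for every $a$ there is a square matrix $M$ with
$$MM^T\in\mathcal C_a,\qquad\operatorname{ran}P\subset\operatorname{ran}M\quad\text{for all }P\in\mathcal C_a.\tag{4.5}$$

By the Tarski–Seidenberg theorem, (4.5) is a semialgebraic condition on $(a,M)$. We use two standard facts [BCR]:

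- A surjective semialgebraic map has a semialgebraic section.
- The domain of a semialgebraic map has a finite partition into smooth embedded submanifolds, on each of which the map is smooth.

They give a solution $M(a)$ of (4.5) that is smooth on each piece of such a partition. The preimages of the pieces under $v\mapsto a(v)$ are finitely many locally closed sets covering $\Omega$. A locally closed set with empty interior is nowhere dense, so one preimage has nonempty interior. On that interior $M(a(v))$ is smooth.

The columns $E_1,\dots,E_{n-1}$ of $M(a(v))$ are smooth vector fields. By (4.5), their span contains the range of every $P\in\mathcal C(v)$, and
$$\sum_ig_x(E_i,E_i)=\sum_ig_o(E_i,E_i)\qquad\text{for all }x\in X.\tag{4.6}$$
After shrinking, the right side of (4.6) is at most a constant $C^2$.

Consider the Lie algebra generated by the $E_i$. Restrict to the open set where its values span a space of maximal dimension $p$. Here $p\ge1$, because $Q\ne0$ almost everywhere. On this set the values form a smooth involutive distribution. Frobenius' theorem gives coordinates $(y,s)$ in which it is spanned by the $\partial/\partial y_i$. This proves (i).

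On the plaque $\{s=0\}$ the fields $E_i$ are bracket generating. By the Chow–Rashevskii theorem [ABB, Chapter 3], their control distance induces the usual topology of the plaque. So every point of the plaque near $v_0$ is joined to $v_0$ by a curve with
$$\dot c=\sum_iu_i(t)E_i(c),\qquad\int|u(t)|\,dt\le1/C.$$
By (4.6) and Cauchy–Schwarz, $w_x\circ c$ has length at most $1$ for every $x$. This proves (ii). ∎

### Step 5. The contradiction

Put $x_t=\gamma_{v_0}(t)$, so that $w_{x_t}(v_0)=\dot\gamma_{v_0}(t)$. Let $v=(y,0)$ with $y\in Y$. By Lemma 7(ii),
$$\frac d{dt}b_v(x_t)=-\langle w_{x_t}(v),w_{x_t}(v_0)\rangle\le-\frac12 .$$
Hence
$$b_{(y,0)}(x_t)\le-t/2\qquad(y\in Y,\ t\ge0).\tag{4.7}$$

Fix a nonzero real $\phi_1\in C_c^\infty(Y)$. In (4.4) take $\phi=\phi_1(y)\chi(s)$, where $\chi$ is supported near $0$ and $\int\chi^2ds=1$. If $p=n-1$, omit $\chi$.

By Lemmas 5 and 7(i), $Q(d\chi,\cdot)=0$ almost everywhere. Thus
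$$Q(d\phi,d\phi)=\chi^2\,Q(d\phi_1,d\phi_1).$$
Since $Q$ is bounded, the right side of (4.4) is at most a constant $C_1$ independent of $\chi$ and $x$.

Write $dv=j(y,s)\,dy\,ds$, with $j$ smooth and positive. Fix $t$, and let $\chi^2ds$ tend to the Dirac mass at $0$. Since $b_v(x_t)$ is continuous in $v$, (4.4) and (4.7) give
$$\frac{\rho t}2\int\phi_1^2\,j(y,0)\,dy\ \le\ -\rho\int b_{(y,0)}(x_t)\,\phi_1^2\,j(y,0)\,dy\ \le\ C_1.$$
As $\rho>0$, this is false for large $t$.

So case (a) of Lemma 1 holds. The remaining assertions of Theorem A follow from Knieper's equivalences [Kn, §4]. ∎

## 5. Proof of Theorem B

The base point $o$ is now arbitrary, and Gromov products are taken at $o$. They increase along rays from $o$, and we extend them to $\partial X$ by taking limits along these rays. In particular $2(x|\eta)=|x|-B_\eta(x)$.

By Theorem A there is $\delta$ such that $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$ on $X\cup\partial X$. Together with monotonicity, this gives
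$$e^{-(x|\eta)}\asymp e^{-|x|}+\nu(\xi_x,\eta).\tag{5.1}$$
A small power of $\nu$ is comparable to a metric [BH, III.H.3]. So the usual covering theorems, and the differentiation theorems for doubling measures [He], apply to $\nu$.

### Part 1

This is the usual shadow argument; the upper bound also appears in [BKP]. Let $T\ge1$ and $x=\gamma_\xi(T)$. If $\gamma_\eta$ meets $B(x,1)$ at $z$, then $(\xi|\eta)\ge(x|z)>T-1$. Integrating in polar coordinates gives
$$\operatorname{vol}B(x,1)\lesssim e^{hT}\lambda_o(\mathscr B(\xi,e^{1-T})).$$

Conversely, if $(\xi|\eta)>T$, then $(x|\gamma_\eta(T))\ge T-2\delta$. Thus $\gamma_\eta([T,T+1])\subset B(x,4\delta+2)$, and
$$e^{hT}\lambda_o(\mathscr B(\xi,e^{-T}))\lesssim\operatorname{vol}B(x,4\delta+2).$$
The volume of a ball does not depend on its centre, so Part 1 follows.

### A kernel estimate

Let $\sigma=\operatorname{Re}\beta\ge0$ and $r=|x|$. By (5.1),
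$$K_\sigma(x,\eta):=e^{(\rho-\sigma)r}\bigl|e^{-(\rho+\beta)B_\eta(x)}\bigr|\asymp\frac{e^{-2\sigma r}}{(e^{-r}+\nu(\xi_x,\eta))^{h+2\sigma}}.\tag{5.2}$$
For a finite positive measure $\omega$, a point $\xi$ and an integer $j\ge0$, put
$$\Theta_j=e^{hj}\,\omega\{\eta:\nu(\xi,\eta)\le e^{-j}\}.$$
If $x\in\Gamma_a(\xi)$, we may replace $\xi_x$ by $\xi$ in (5.2), with constants depending on $a$. Summing a geometric series gives
$$(e^{-r}+\nu)^{-h-2\sigma}\asymp\sum_{0\le j\le r}e^{(h+2\sigma)j}\mathbf 1_{\{\nu\le e^{-j}\}}\qquad(0\le\nu\le1).$$
Hence
$$\int K_\sigma(x,\eta)\,d\omega(\eta)\asymp\sum_{0\le j\le r}e^{-2\sigma(r-j)}\,\Theta_j\qquad(x\in\Gamma_a(\xi)).\tag{5.3}$$

### Part 2

The function $y=A^{1/2}\varphi_\beta$ solves
$$y''=(\beta^2+V-\rho^2)\,y,\tag{5.4}$$
and $V-\rho^2=O(e^{-\varepsilon r})$ by Lemma 1(a). By standard asymptotic integration [Ha, Chapters X, XI], there is a basis of solutions asymptotic to $e^{\pm\beta r}$, together with their first derivatives, when $\operatorname{Re}\beta>0$. When $\beta=0$ there is a basis asymptotic to $r$ and $1$. So the limits defining $c_\beta$ exist.

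For real $\beta\ge0$, Part 1 and (5.3) with $\omega=\lambda_o$ show that $c_\beta>0$. Suppose that $\beta$ is not real, $\operatorname{Re}\beta>0$ and $c_\beta=0$. Then $y$ and $y'$ decay exponentially. The function $\operatorname{Im}(\bar yy')=A\operatorname{Im}(\bar\varphi_\beta\varphi_\beta')$ therefore vanishes at $0$ and at $\infty$. But its derivative is $\operatorname{Im}(\beta^2)|y|^2$, and $\operatorname{Im}(\beta^2)\ne0$. This contradiction shows that $c_\beta\ne0$.

Let $f=d\mu_{ac}/d\lambda_o$. By Part 1 and Lebesgue differentiation, for almost every $\xi$ the measure $\omega=|\mu-f(\xi)\lambda_o|$ satisfies $\Theta_j\to0$. Fix such a $\xi$. We have
$$e^{(\rho-\sigma)r}\,\bigl|\mathcal P_\beta\mu(x)-f(\xi)\varphi_\beta(r)\bigr|\le\int K_\sigma(x,\eta)\,d\omega(\eta).$$
If $\sigma>0$, the right side tends to $0$ in $\Gamma_a(\xi)$ by (5.3).

Now let $\beta=0$; regions of the type $\Gamma_a^*$ go back to Sjögren [Sj]. Let $x\in\Gamma_a^*(\xi)$ and $t=(1+r)^{1/h}e^{-r}$. On $\mathscr B(\xi,e^\delta at)$ use the bound $K_0\lesssim e^{hr}=(1+r)t^{-h}$. Outside this ball, $\nu(\xi_x,\eta)\ge e^{-\delta}\nu(\xi,\eta)$. Therefore
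$$\frac1{1+r}\int K_0(x,\eta)\,d\omega(\eta)\lesssim t^{-h}\,\omega(\mathscr B(\xi,e^\delta at))+\frac1{1+r}\sum_{0\le j\le r}\Theta_j\longrightarrow0.$$
Since $\varphi_0(r)\sim c_0re^{-\rho r}$, this proves Part 2.

### Part 3

Let $u>0$ satisfy $\Delta u=(\beta^2-\rho^2)u$, where $\beta^2$ is necessarily real. Since $\Delta$ commutes with spherical averaging, the mean of $u$ over the sphere of radius $r$ about $x$ is $u(x)\varphi_\beta(r)$. So $\varphi_\beta>0$. If $\beta^2<0$, real solutions of (5.4) oscillate by Sturm comparison. Hence we may take $\beta\ge0$.

We first check that $d(x,z)-|z|\to B_\xi(x)$ as $z\to\xi$. These functions of $x$ are $1$-Lipschitz. Any locally uniform subsequential limit $b$ satisfies $\Delta b=h$ and $b(o)=0$. By the triangle inequality it also satisfies $b\le d(\cdot,\gamma_\xi(t))-t$ for all $t>0$. So $B_\xi-b$ is a nonnegative harmonic function vanishing at $o$, and $b=B_\xi$.

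We now use Patterson's construction. For $s>\rho+\beta$ put
$$I(s)=\int_Xe^{-s|z|}\varphi_\beta(|z|)\,d\mathrm{vol}(z),\qquad d\mu_s=I(s)^{-1}e^{-s|z|}u(z)\,d\mathrm{vol}(z).$$
By Part 2, $I(s)$ is finite and tends to $\infty$ as $s\downarrow\rho+\beta$. The mean value formula gives
$$u(x)=\int e^{-s(d(x,z)-|z|)}\,d\mu_s(z).$$
In particular $\mu_s$ has mass $u(o)$. Let $\mu$ be a weak limit point on the compact space $X\cup\partial X$ as $s\downarrow\rho+\beta$. It is carried by $\partial X$, because $I(s)\to\infty$. Passing to the limit gives $u=\mathcal P_\beta\mu$.

For uniqueness, consider the positive kernel $e^{-(\rho+\beta)B_\eta(\gamma_\xi(r))}/\varphi_\beta(r)$. By the mean value formula, its integral against $d\lambda_o(\xi)$ is $1$. By (5.2) and Part 2, it tends to $0$ uniformly on $\{\nu(\xi,\eta)\ge t\}$ for each $t>0$. Hence $\mu$ is the weak limit of $u(\gamma_\xi(r))\varphi_\beta(r)^{-1}d\lambda_o(\xi)$, and so it is determined by $u$.

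### Part 4

We use covering arguments as in [De, §4]. Put
$$D(\xi)=\limsup_{t\to0}\,t^{\alpha-h}\,|\mu|(\mathscr B(\xi,t)).$$
Take $\omega=|\mu|$ in (5.3) and multiply by $e^{-\alpha r}$. The right side becomes
$$\sum_{0\le j\le r}e^{-(2\sigma+\alpha)(r-j)}\,e^{-\alpha j}\Theta_j.$$
Since $2\sigma+\alpha>0$, we get $L_a\lesssim D$, with a constant depending on $a$. If $\mu\ge0$ and $\beta$ is real, the last term of the sum shows that the radial upper limit is $\gtrsim D$.

Each point of $\{D>L\}$ is the centre of balls of arbitrarily small radius $t$ with $t^{h-\alpha}<|\mu|(\mathscr B(\xi,t))/L$. The Vitali covering lemma gives
$$\mathcal H^{h-\alpha}\{D>L\}\lesssim|\mu|(\partial X)/L.$$
Taking $L=1/i$ for $i\in\mathbb N$, and then letting $L\to\infty$, proves the two size estimates.

For the converse we may assume $\alpha<h$, since otherwise $E$ is empty. For each $l\ge1$, cover $E$ by balls $\mathscr B(\xi_{il},t_{il})$ with $\sum_it_{il}^{h-\alpha}<2^{-l}$. The finite measure $\mu=\sum_{i,l}l\,t_{il}^{h-\alpha}\delta_{\xi_{il}}$ has $D=\infty$ on $E$.

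### Part 5

We follow the decomposition in [De, §5]. The Green function is a constant multiple of $\int_r^\infty A(s)^{-1}ds$. By Theorem A it is comparable to $e^{-hr}$ for $r\ge1$.

By the Riesz decomposition, $f$ is the sum of its greatest harmonic minorant and the Green potential of $\psi$. Since the potential is not identically infinite, $\int e^{-h|y|}\psi\,d\mathrm{vol}<\infty$. The minorant has finite non-tangential limits almost everywhere by Parts 2 and 3, because $\varphi_\rho\equiv1$. It remains to show that the potential has non-tangential limit $0$ almost everywhere.

Let $\omega_T$ be the image of $\mathbf 1_{\{|y|>T\}}e^{-h|y|}\psi\,d\mathrm{vol}$ under $y\mapsto\xi_y$. We have $d(x,y)\ge|y|+B_{\xi_y}(x)$. So the part of the potential coming from $d(x,y)\ge1$ is at most
$$C_Te^{-h|x|}+C\,\mathcal P_\rho\omega_T(x).$$
By Part 2, its non-tangential upper limit is at most $C\,d(\omega_T)_{ac}/d\lambda_o$ almost everywhere, for every $T\in\mathbb N$. Since $\omega_T(\partial X)\to0$, this upper limit vanishes almost everywhere.

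Since $p>n/2$, Hölder's inequality bounds the remaining part by $C\|\psi\|_{L^p(B(x,1))}$. By Part 1,
$$\lambda_o\{\xi:y\in\Gamma_a(\xi)\}\le C_ae^{-h|y|}.$$
Fubini's theorem then shows that, for almost every $\xi$, we have $\psi\in L^p(\Gamma_a(\xi))$ for all $a$. By (5.1), the $1$-neighbourhood of a cone, with $o$ removed, lies in a wider cone. So $\|\psi\|_{L^p(B(x,1))}\to0$ as $x\to\xi$ non-tangentially. ∎

## References

- [ABB] A. Agrachev, D. Barilari, U. Boscain, *A Comprehensive Introduction to Sub-Riemannian Geometry*, Cambridge Univ. Press, 2020.
- [An] A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary, *Ann. of Math.* 125 (1987); and Théorie du potentiel sur les graphes et les variétés, Lecture Notes in Math. 1427 (1990).
- [ARRV] G. Alessandrini, L. Rondi, E. Rosset, S. Vessella, The stability for the Cauchy problem for elliptic equations, *Inverse Problems* 25 (2009), 123004.
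- [AS] M. Anderson, R. Schoen, Positive harmonic functions on complete manifolds of negative curvature, *Ann. of Math.* 121 (1985).
- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [BKP] K. Biswas, G. Knieper, N. Peyerimhoff, The Fourier transform on harmonic manifolds of purely exponential volume growth, *J. Geom. Anal.* 31 (2021); arXiv:1905.04112.
- [BM] E. Bierstone, P. Milman, Semianalytic and subanalytic sets, *Publ. Math. IHÉS* 67 (1988).
- [De] U. Dewan, Boundary behaviour of eigenfunctions and superharmonic functions on harmonic manifolds of purely exponential volume growth, arXiv:2607.09636.
- [Ha] P. Hartman, *Ordinary Differential Equations*, Wiley, 1964.
- [He] J. Heinonen, *Lectures on Analysis on Metric Spaces*, Springer, 2001.
- [Kn] G. Knieper, New results on noncompact harmonic manifolds, *Comment. Math. Helv.* 87 (2012); arXiv:0910.3872.
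- [KP1] G. Knieper, N. Peyerimhoff, Noncompact harmonic manifolds, arXiv:1302.3841.
- [KP2] G. Knieper, N. Peyerimhoff, Harmonic functions on rank one asymptotically harmonic manifolds, *J. Geom. Anal.* 26 (2016).
- [Mi] H. L. Michelson, Fatou theorems for eigenfunctions of the invariant differential operators on symmetric spaces, *Trans. Amer. Math. Soc.* 177 (1973).
- [Ni] Y. Nikolayevsky, Two theorems on harmonic manifolds, *Comment. Math. Helv.* 80 (2005).
- [RS] A. Ranjan, H. Shah, Harmonic manifolds with minimal horospheres, *J. Geom. Anal.* 12 (2002).
- [Sj] P. Sjögren, Une remarque sur la convergence des fonctions propres du laplacien à valeur propre critique, Lecture Notes in Math. 1096 (1984); and Convergence for the square root of the Poisson kernel, *Pacific J. Math.* 131 (1988).
- [Sz] Z. I. Szabó, The Lichnerowicz conjecture on harmonic manifolds, *J. Differential Geom.* 31 (1990).
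- [Zi] A. Zimmer, Boundaries of non-compact harmonic manifolds, *Geom. Dedicata* 168 (2014).
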